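\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\left( #1 \right)}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem*{notation}{Notation}

\title[Manifolds with Arbitrary Ends]{Heat Kernels and Square Functions on Manifolds with Arbitrary Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be a connected sum of finitely many complete manifolds $\M_i$. We prove matching upper and lower bounds, on and off the diagonal, for the heat kernel of $\M$ in terms of quantities computed on each end separately. Nothing is assumed about the ends: no doubling, Harnack inequality, curvature bound or transience. In particular, on every complete manifold the decay of the heat kernel at a point is stable under compact surgery.

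For ends that satisfy the Li--Yau estimate, we deduce the formula at the center put forward by Grigor'yan, Ishiwata and Saloff-Coste, with no restriction on the volume functions. If the parabolic ends have relatively connected annuli, we obtain a single closed formula for the whole kernel, which contains the previously known cases. We also show that, for Li--Yau ends, the vertical square function of the heat semigroup is of weak type $(1,1)$.
\end{abstract}

\maketitle

\section{Introduction}

A great deal of harmonic analysis on a complete Riemannian manifold rests on knowing the size of its heat kernel $p(t,x,y)$. The model answer is the Li--Yau estimate
\begin{equation}\label{eq:LY}
p(t,x,y) \asymp \frac{1}{V(x,\sqrt t)}\, e^{-b\, d(x,y)^2/t},
\end{equation}
where $V(x,r)$ is the volume of the ball $B(x,r)$. Here and below, $f\asymp F_b$ means that $C^{-1}F_{b_1}\le f\le C F_{b_2}$ for some positive constants $C,b_1,b_2$. We call a manifold satisfying \eqref{eq:LY} a Li--Yau manifold. By a theorem of Grigor'yan and Saloff-Coste (see \cite{SC}), these are the manifolds with the doubling property and a scale invariant Poincar\'e inequality. Analysis beyond the doubling condition therefore needs heat kernel estimates of another shape. The basic source of such estimates is the following construction.

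\begin{deff}\label{def:sum}
Let $\M_1,\dots,\M_l$ be complete, connected, non-compact manifolds of the same dimension $N\ge2$. A connected manifold $\M$ is a connected sum $\M_1\#\cdots\#\M_l$ if, for some compact $K\subset\M$, the set $E:=\M\setminus K$ is a disjoint union of open sets $E_1,\dots,E_l$, with $E_i$ isometric to $\M_i\setminus K_i$ for a compact $K_i$, and $\M$ is complete. We call $K$ the center and the $E_i$ the ends.
\end{deff}

The gluing problem asks for two-sided estimates of the heat kernel of $\M$ in terms of the separate ends. Its solution for the model ends $\R^{n_i}\times(\text{compact})$ underlies the work on maximal functions and functional calculus in \cite{DLS,BDLW}. The same manifolds are the setting of the results of Hassell and Sikora on Riesz transforms \cite{HS}, and of Bailey and Sikora on square functions \cite{BS}, which were the starting point of this article. See \cite{He,CLY,LSW} for later developments.

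To describe what is known, fix points $o\in K$ and $o_i\in K_i$. Let $p_i$ be the heat kernel of $\M_i$, let $V_i(x,r)$ be its volume function, and write $V_i(r)=V_i(o_i,r)$. For $t\ge1$ set
$$
h_i(t):=1+\int_1^t p_i(s,o_i,o_i)\,ds,\qquad h(t):=\min_i h_i(t).
$$
Thus $h_i$ is bounded exactly when $\M_i$ is non-parabolic. We say that $\M_i$ has relatively connected annuli, or (RCA), if for some $A>1$ and all large $r$ any two points at distance $r$ from $o_i$ can be joined within $B(o_i,Ar)\setminus B(o_i,r/A)$.

\begin{itemize}
\item Grigor'yan and Saloff-Coste \cite{GS09} solved the gluing problem when all $\M_i$ are Li--Yau manifolds, at least one is non-parabolic, and the parabolic ones satisfy (RCA).
\item Grigor'yan, Ishiwata and Saloff-Coste \cite{GIS18} treated parabolic Li--Yau ends with (RCA) when each volume function is either critical, $V_i(r)\simeq r^2$, or subcritical, $h_i(r^2)\simeq r^2/V_i(r)$.
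\item For general Li--Yau ends with (RCA), the same authors \cite{GIS21,GIS23} put forward the formula
\begin{equation}\label{eq:GIS}
p(t,o,o)\simeq \frac{\min_i h_i(t)^2}{\min_i V_i(\sqrt t)\,h_i(t)^2},\qquad t\ge1 .
\end{equation}
They proved the upper bound. They obtained the lower bound under additional assumptions on the volume functions, by which one end dominates the others, and constructed ends with oscillating volume that escape these assumptions.
\item Outside the Li--Yau class, upper bounds can be obtained by gluing Faber--Krahn inequalities \cite{GS16}. We know of no two-sided estimate for general ends.
\end{itemize}

Our aim is to solve the gluing problem with no hypothesis on the ends. Let $\Delta_E\geq0$ be the Dirichlet Laplacian on $E$, and let $p_E$ be its heat kernel. Fix $0\le\psi\in C_c^\infty(E)$ that does not vanish identically on any component of $E$, and define for $t>0$
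$$
\varphi_x(t):=e^{-t\Delta_E}\psi(x),\qquad q(t):=\ip{e^{-t\Delta_E}\psi}{\psi},\qquad m(t):=\int_0^t s\,q(s)\,ds .
$$
Since $\Delta_E$ is the direct sum of the operators $\Delta_{E_i}$, these quantities involve no interaction between the ends. In particular $q=\sum_i q_i$, where $q_i$ depends only on $E_i$. Put
\begin{equation}\label{eq:Theta}
\Theta_b(t):=h(t)^2\,q(bt)+\frac{h(t)}{t}\exp\br{-\frac{b\,t}{h(t)\,m(t)}},\qquad t\ge1,
\end{equation}
and $\Theta_b:=1$ on $(0,1)$. Functions of time are extended by zero to $t\le0$, and $*$ denotes convolution in time.

\begin{thm}\label{thm:Main}
Let $\M=\M_1\#\cdots\#\M_l$ be any connected sum.
\begin{enumerate}
\item[(i)] For $t\ge1$ we have $p(t,o,o)\asymp\Theta_b(t)$.
\item[(ii)] There are $b_1,b_2>0$ such that, for all $t>0$ and all $x,y$ outside a fixed compact set,
\begin{align*}
p(t,x,y)&\gtrsim p_E(t,x,y)+(\varphi_x*\Theta_{b_1}*\varphi_y)(t-1),\\
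p(t,x,y)&\lesssim p_E(t,x,y)+(\varphi_x*\Theta_{b_2}*\varphi_y)(t+1).
\end{align*}
\item[(iii)] If $\widetilde\M$ is another connected sum with the same ends and $\tilde o\in\widetilde\M$, then its heat kernel satisfies $p(t,o,o)\asymp\tilde p(bt,\tilde o,\tilde o)$ for $t\ge1$.
\end{enumerate}
\end{thm}

The case $l=1$ is allowed, so (iii) applies to an arbitrary compact change of metric and topology on an arbitrary complete non-compact manifold. Under a mild condition, (i) becomes an addition law: the quantity $p/h^2$ is additive under connected sums.

\begin{thm}\label{thm:Add}
Suppose that there are $C>0$ and $\theta<1$ such that
\begin{equation}\label{eq:R}
h_i(T)\le C\,(T/t)^{\theta}\,h_i(t)\qquad (T\ge t\ge1,\ 1\le i\le l).
\end{equation}
Then
$$
\frac{p(t,o,o)}{h(t)^2}\asymp\sum_{i=1}^l\frac{p_i(bt,o_i,o_i)}{h_i(t)^2},\qquad t\ge1 .
$$
Condition \eqref{eq:R} holds for every non-parabolic manifold and for every non-compact Li--Yau manifold. In particular, \eqref{eq:GIS} holds for all Li--Yau ends, even without {\rm(RCA)}.
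\end{thm}

For Li--Yau ends the convolution in Theorem \ref{thm:Main} can be evaluated. Write $\abs x=1+d(o,x)$. For $x\in E_i$ and $t\ge1$ define
$$
D(x,t):=\frac{h_i(\min(\abs x^2,t))}{h_i(2t)},\qquad
\omega_k(x,t):=\delta_{ik}D(x,t)+\big(1-D(x,t)\big)\frac{h(t)}{h_k(t)} .
$$
One should think of $\omega_k(x,t)$ as the probability that Brownian motion started at $x$ leaves $B(o,2\sqrt t)$ through the $k$-th end.

\begin{thm}\label{thm:LY}
Suppose that all $\M_i$ are Li--Yau manifolds and that the parabolic ones satisfy {\rm(RCA)}. Then for $x\in E_i$, $y\in E_j$ and $t\ge1$,
\begin{equation}\label{eq:Full}
\begin{split}
p(t,x,y)\asymp{}&\ \delta_{ij}\frac{D(x,t)D(y,t)}{V_i(x,\sqrt t)}\,e^{-b\,d(x,y)^2/t}\\
&+e^{-b(\abs x^2+\abs y^2)/t}\sum_{k=1}^l\frac{\omega_k(x,t)\,\omega_k(y,t)}{V_k(\sqrt t)} .
\end{split}
\end{equation}
\end{thm}

This one formula covers the parabolic, non-parabolic and mixed cases, however the volume functions oscillate. It also yields pointwise bounds for $\nabla_x p$, whose absence was an obstacle in \cite{BS}; see Remark \ref{rmk:Grad}.

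We now outline the proof of Theorem \ref{thm:Main}. The passage from the center to general $x,y$ is a first entrance decomposition of the kind introduced in \cite{GS09}, and is carried out in Section \ref{sec:Off}. The real issue is (i). A path from $o$ to $o$ either spends most of its time in one long excursion into an end, or makes only short excursions. These alternatives correspond to the two terms of \eqref{eq:Theta}, as in renewal theory. One cannot estimate the excursions one at a time, since a constant would be lost at each visit to the center.

Instead, in Section \ref{sec:Low} we compare the low energy spectral projections of $\Delta$ and $\Delta_E$. Their interaction is expanded in the series that solves a Sylvester equation, a device familiar from the perturbation theory of spectral subspaces \cite{DK}. All terms of the series are localized near the center, and their sum can be absorbed below an explicit energy threshold. That threshold produces the exponential in \eqref{eq:Theta}. The matching lower bound, in Section \ref{sec:Reverse}, follows from positivity.

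\begin{rmk}
The dilation constants $b$ cannot be removed, since a compact change of metric can move a positive eigenvalue at the bottom of the spectrum. The second term of \eqref{eq:Theta} is also needed. If all ends are hyperbolic cusps, then $q$ decays exponentially while $p(t,o,o)$ has a positive limit. Finally, \eqref{eq:R} cannot be dropped from Theorem \ref{thm:Add}. For one cusp and one end $\R^5$, Theorem \ref{thm:Main} gives $p(t,o,o)\simeq t^{-5/2}$, whereas the addition law would give $t^{-2}$.
\end{rmk}

\begin{rmk}
Theorem \ref{thm:Add} uses the heat kernel of each $\M_i$ at one point only. It thus applies equally to fractal-like ends and to ends of exponential growth. For arbitrary non-parabolic ends it reads $p(t,o,o)\asymp\sum_ip_i(bt,o_i,o_i)$. If $p_i(t,o_i,o_i)\simeq t^{-\alpha_i}$ with $0<\alpha_i\ne1$, then $p(t,o,o)\simeq t^{-\alpha}$, where $\alpha=\max\alpha_i$ if all $\alpha_i<1$, and $\alpha=1+\min\abs{\alpha_i-1}$ otherwise.
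\end{rmk}

Lastly we return to the vertical square function, in its semigroup form
$$
\mathcal Gf(x):=\br{\int_0^\infty\abs{\nabla e^{-t\Delta}f(x)}^2dt}^{\frac12}.
$$
It is bounded on $L^p$ for $1<p\le2$ on every complete manifold, and of weak type $(1,1)$ on Li--Yau manifolds \cite{CDL}. Weak type $(1,1)$ was proved in \cite{BS} for the resolvent version on the model manifolds. It was recently proved on all complete manifolds for the Poisson version \cite{LLL}, following the solution of the Coulhon--Duong conjecture in \cite{CJLL}. By subordination, both versions are pointwise dominated by a multiple of $\mathcal G$. The following complement has a short proof that is independent of the theorems above.

\begin{thm}\label{thm:Square}
If all $\M_i$ are Li--Yau manifolds, then $\mathcal G$ is of weak type $(1,1)$ on $\M$.
\end{thm}

\section{Preliminaries}\label{sec:Prelim}

We fix a connected sum $\M$, with Riemannian measure $\mu$ and Laplacian $\Delta\ge0$. Here and in the statements above, the center is taken large enough that $K$ and the $K_i$ are closures of smooth open sets containing $o$ and $o_i$, the isometries of Definition \ref{def:sum} extend across the boundaries, and no component of $E$ is relatively compact. Each $\M_i$ is itself a connected sum with one summand, with center $K_i$ and test function $\psi\one_{E_i}$. Everything proved for $\M$ therefore applies to $\M_i$.

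\begin{notation}
The constants implicit in $\lesssim$ and $\simeq$ may depend on the manifolds, on $\psi$ and on fixed auxiliary sets and parameters, but not on $t,\lambda,x,y$. Norms without a subscript are $L^2$ norms or $L^2$ operator norms, and $\norm f_\Omega:=\norm{\one_\Omega f}$. Functions on $E$ are extended by zero. We write $\mathcal E_\lambda(f):=\norm{\nabla f}^2+\lambda\norm f^2$ and
$$
u(t):=\ip{e^{-t\Delta}\psi}{\psi},\qquad t>0 .
$$
The corresponding function on $\M_i$ is denoted by $u_i$.
\end{notation}

\subsection{Heat Kernels on Compact Sets}

The only Harnack inequality used for Theorem \ref{thm:Main} is the classical local one. Let $F$ be a compact subset of a connected open set $U$, and let $0<\tau<\tau'$. Every solution $v\ge0$ of the heat equation on $(t-\tau,\infty)\times U$ satisfies
\begin{equation}\label{eq:Harnack}
v(t,z)\lesssim v(t',z')\qquad(z,z'\in F,\ \ \tau\le t'-t\le\tau').
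\end{equation}

\begin{lem}\label{lem:Local}
Let $F\subset\M$ and $F'\subset E$ be compact, and let $\tau>0$. For $t\ge\tau$,
$$
p(t,z,z')\simeq u(t)\quad(z,z'\in F),\qquad p_E(t,z,z')\lesssim q(t)\quad(z,z'\in F').
$$
For all $t>0$,
\begin{equation}\label{eq:LocalNorm}
\norm{\one_Fe^{-t\Delta}\one_F}\lesssim u(t),\qquad \norm{\one_{F'}e^{-t\Delta_E}\one_{F'}}\lesssim q(t).
\end{equation}
\end{lem}

\begin{proof}
By the spectral theorem, $u$ and $q$ are bounded, positive, non-increasing and log-convex on $(0,\infty)$. Hence $u(t+\tau)\simeq u(t)$ for $t>0$. Apply \eqref{eq:Harnack} in each variable with time step $\tau/4$, and integrate against $\psi\otimes\psi$. This gives
$$
u(t-\tau/2)\lesssim p(t,z,z')\lesssim u(t+\tau/2).
$$
The same argument in the component of $E$ containing $z$ gives $p_E(t,z,z)\lesssim q(t)$. The off-diagonal bound follows from $p_E(t,z,z')^2\le p_E(t,z,z)\,p_E(t,z',z')$. These bounds imply \eqref{eq:LocalNorm} for $t\ge1$, and for $t\le1$ it is trivial.
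\end{proof}

\subsection{Resolvents on $\M$ and on the Ends}

For $\lambda>0$ let
$$
w_\lambda:=(\Delta+\lambda)^{-1}\psi,\qquad v_\lambda:=(\Delta_E+\lambda)^{-1}\psi,
$$
and
$$
g_\lambda:=\ip{w_\lambda}{\psi}=\int_0^\infty e^{-\lambda s}u(s)\,ds,\qquad
m_\lambda:=\norm{v_\lambda}^2=\int_0^\infty s\,e^{-\lambda s}q(s)\,ds .
$$
Both $g_\lambda$ and $m_\lambda$ decrease in $\lambda$, so they are bounded below for $\lambda\le1$. Note that $\mathcal E_\lambda(w_\lambda)=g_\lambda$. Integrating \eqref{eq:LocalNorm} gives, for all $\lambda>0$,
\begin{equation}\label{eq:ResNorm}
\begin{split}
\norm{\one_F(\Delta+\lambda)^{-1}\one_F}&\lesssim g_\lambda,\\
\norm{(\Delta_E+\lambda)^{-1}\one_{F'}}^2=\norm{\one_{F'}(\Delta_E+\lambda)^{-2}\one_{F'}}&\lesssim m_\lambda .
\end{split}
\end{equation}
Lemma \ref{lem:Local} also shows that, on any compact set,
\begin{equation}\label{eq:wLower}
w_\lambda\gtrsim\int_1^\infty e^{-\lambda s}u(s)\,ds\gtrsim g_\lambda\qquad(0<\lambda\le1).
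\end{equation}

\begin{lem}\label{lem:Cap}
For $t\ge1$ we have $m_{1/t}\simeq m(t)$ and $g_{1/t}\simeq\int_0^tu(s)\,ds\simeq h(t)$.
\end{lem}

\begin{proof}
The first two equivalences follow from the monotonicity of $q$ and $u$. For the last, let $\lambda=1/t$ and
$$
\kappa_\lambda:=\inf\{\mathcal E_\lambda(f): f\in W^{1,2}(\M),\ f=1\text{ on }K\}.
$$
For every admissible $f$, \eqref{eq:ResNorm} gives
$$
\mu(K)\le\|\one_K(\Delta+\lambda)^{-1/2}\|^2\,\mathcal E_\lambda(f)\lesssim g_\lambda\,\mathcal E_\lambda(f).
$$
By \eqref{eq:wLower}, the function $\min(1,Cw_\lambda/g_\lambda)$ is admissible for a fixed large $C$, and its energy is at most $C^2/g_\lambda$. Hence $\kappa_\lambda\simeq1/g_\lambda$.

The same argument on $\M_i$ gives $\kappa_{i,\lambda}\simeq1/h_i(t)$ for the corresponding infimum. The minimization decouples over the ends:
$$
\kappa_\lambda-\lambda\mu(K)=\sum_i\big(\kappa_{i,\lambda}-\lambda\mu(K_i)\big),
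$$
and each summand is non-negative. Thus $\kappa_\lambda\simeq\sum_i\kappa_{i,\lambda}\simeq1/h(t)$.
\end{proof}

In particular $h(2t)\simeq h(t)$ and $h_i(2t)\simeq h_i(t)$, which we use without comment.

\begin{lem}\label{lem:Dom}
For $0<\lambda\le1$ we have $w_\lambda\gtrsim g_\lambda v_\lambda\geq0$ on $\M$. Consequently,
\begin{equation}\label{eq:Dom}
g_\lambda^2m_\lambda\lesssim\norm{w_\lambda}^2\le g_\lambda/\lambda .
\end{equation}
\end{lem}

\begin{proof}
Since $v_\lambda$ vanishes on $K$, the Poincar\'e inequality on a bounded smooth domain containing $K\cup\supp\psi$ gives
$$
\mathcal E_\lambda(v_\lambda)=\ip{v_\lambda}{\psi}\lesssim\norm{\nabla v_\lambda}.
$$
Hence $\ip{v_\lambda}{\psi}\lesssim1$ uniformly in $\lambda$, that is, $\int_0^\infty q<\infty$. By Lemma \ref{lem:Local}, $v_\lambda\lesssim1$ on $\supp\psi$.

In view of \eqref{eq:wLower}, for a fixed large $C$ the function $z:=(v_\lambda-Cw_\lambda/g_\lambda)_+$ vanishes on $\supp\psi$. It lies in $W_0^{1,2}(E)$, because $0\le z\le v_\lambda$. Testing the equations for $v_\lambda$ and $w_\lambda$ with $z$ gives
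$$
\mathcal E_\lambda(z)=(1-C/g_\lambda)\ip{\psi}{z}=0 .
$$
Thus $z=0$. The last inequality in \eqref{eq:Dom} follows from $\mathcal E_\lambda(w_\lambda)=g_\lambda$.
\end{proof}

\section{The Low Energy Spectral Projections}\label{sec:Low}

In this section we prove the upper bound in Theorem \ref{thm:Main}(i). Fix a relatively compact open set $\Omega\supset K\cup\supp\psi$, and a real $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $K$. Put $\eta:=1-\chi$ and
$$
F:=(\overline\Omega\cap\supp\eta)\cup\supp\psi ,
$$
a compact subset of $E$. Let $\Pi_\lambda$ and $\Pi^E_\lambda$ be the spectral projections of $\Delta$ and $\Delta_E$ for the interval $[0,\lambda]$, and define
$$
\mathcal N(\lambda):=\norm{\one_\Omega\Pi_\lambda}^2,\qquad \mathcal N_E(\lambda):=\norm{\one_F\Pi^E_\lambda}^2 .
$$
We have $\Pi_\lambda\le2\lambda(\Delta+\lambda)^{-1}$ and $\Pi_\lambda^E\le e^{\lambda s}e^{-s\Delta_E}$ as quadratic forms. So \eqref{eq:ResNorm} and \eqref{eq:LocalNorm} give
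\begin{equation}\label{eq:Trivial}
\mathcal N(\lambda)\lesssim\lambda g_\lambda,\qquad \mathcal N_E(\lambda)\lesssim e^{\lambda s}q(s)\qquad(\lambda,s>0).
\end{equation}
The next proposition is the key step of the article.

\begin{prop}\label{prop:Key}
There is $\varepsilon_0>0$ such that
$$
\mathcal N(\lambda)\lesssim g_\lambda^2\,\mathcal N_E(2\lambda)
$$
whenever $0<\lambda\le1$ and $\lambda g_\lambda m_\lambda\le\varepsilon_0$.
\end{prop}

\begin{proof}
Write $n:=\mathcal N(\lambda)^{1/2}\le1$. It suffices to prove, for all $0<\lambda\le1$, that
\begin{equation}\label{eq:Absorb}
n\lesssim g_\lambda\,\mathcal N_E(2\lambda)^{1/2}+\lambda g_\lambda m_\lambda\,n .
\end{equation}
The number $n$ is the supremum of $\abs{\ip f\phi}$ over unit vectors $f=\Pi_\lambda f$ and $\phi\in L^2(\Omega)$. Fix such $f$ and $\phi$.

The commutator $B:=[\Delta,\eta]$ is a first order operator whose coefficients are supported in a compact subset of $\Omega\cap F$. If $z$ is in the domain of $\Delta$, then $\eta z$ is in the domain of $\Delta_E$, and
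\begin{equation}\label{eq:Comm}
\Delta_E(\eta z)=\eta\Delta z+Bz,\qquad\norm{Bz}\lesssim\norm z_\Omega+\norm{\Delta z}_\Omega .
\end{equation}
The estimate here is Caccioppoli's inequality.

Set $f_j:=\Delta^j(\Delta+\lambda)f$ for $j\ge0$. These functions lie in the range of $\Pi_\lambda$. Hence, uniformly in $j$,
\begin{equation}\label{eq:fj}
\norm{f_j}\le2\lambda^{j+1},\qquad\norm{f_j}_\Omega\le2\lambda^{j+1}n,\qquad\norm{Bf_j}\lesssim\lambda^{j+1}n .
\end{equation}

Next let $w:=(\Delta+\lambda)^{-1}\phi$, so that $\norm w_\Omega\lesssim g_\lambda$ by \eqref{eq:ResNorm}. By \eqref{eq:Comm},
$$
\eta w=(\Delta_E+\lambda)^{-1}\phi',\qquad\phi':=\eta\phi+Bw,
$$
where $\phi'$ is supported in $F$ and $\norm{\phi'}\lesssim g_\lambda$. Split $\eta w=w_<+w_>$, with $w_<:=\Pi^E_{2\lambda}(\eta w)$. The definition of $\mathcal N_E$ and \eqref{eq:ResNorm} give
\begin{equation}\label{eq:Split}
\norm{w_<}\lesssim\lambda^{-1}g_\lambda\,\mathcal N_E(2\lambda)^{1/2},\qquad\norm{w_>}\lesssim g_\lambda m_\lambda^{1/2}.
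\end{equation}
We now decompose
$$
\ip f\phi=\ip{f_0}{w}=\ip{f_0}{w_<}+\ip{\chi f_0}{w+w_>}+\ip{\eta f_0}{w_>}=:I_1+I_2+I_3 .
$$

\medskip\noindent\underline{\textit{The Terms $I_1$ and $I_2$.}}
By \eqref{eq:fj}, \eqref{eq:Split} and $m_\lambda\gtrsim1$,
$$
\abs{I_1}\lesssim g_\lambda\,\mathcal N_E(2\lambda)^{1/2},\qquad
\abs{I_2}\lesssim\lambda n\,g_\lambda(1+m_\lambda^{1/2})\lesssim\lambda g_\lambda m_\lambda\,n .
$$

\medskip\noindent\underline{\textit{The Term $I_3$.}}
The spectral measure of $w_>$ for $\Delta_E$ is carried by $(2\lambda,\infty)$, so all negative powers of $\Delta_E$ may be applied to it. By \eqref{eq:Comm},
$$
\ip{\eta f_j}{\Delta_E^{-j}w_>}=\ip{Bf_j}{\Delta_E^{-j-1}w_>}+\ip{\eta f_{j+1}}{\Delta_E^{-j-1}w_>}.
$$
The left side is $O(\lambda^{j+1}(2\lambda)^{-j}\norm{w_>})$, which tends to $0$ as $j\to\infty$. Therefore
$$
I_3=\sum_{j\ge0}\ip{Bf_j}{\one_F\Delta_E^{-j-1}w_>}.
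$$
From \eqref{eq:ResNorm} and \eqref{eq:Split},
\begin{align*}
\|\one_F\Delta_E^{-j-1}w_>\|&\le\norm{\one_F(\Delta_E+\lambda)^{-1}}\,\|(\Delta_E+\lambda)\Delta_E^{-j-1}w_>\|\\
&\lesssim m_\lambda^{1/2}(2\lambda)^{-j}\norm{w_>}\lesssim(2\lambda)^{-j}g_\lambda m_\lambda .
\end{align*}
Together with \eqref{eq:fj} this yields $\abs{I_3}\lesssim\lambda g_\lambda m_\lambda\,n\sum_j2^{-j}$. Taking the supremum over $f$ and $\phi$ proves \eqref{eq:Absorb}.
\end{proof}

We may assume that $\varepsilon_0\le g_1m_1$. By the spectral theorem and the monotonicity of $\mathcal N$,
\begin{equation}\label{eq:Laplace}
u(t)=t\int_0^\infty e^{-\lambda t}\norm{\Pi_\lambda\psi}^2d\lambda\lesssim t\int_{1/t}^\infty e^{-\lambda t}\mathcal N(\lambda)\,d\lambda .
\end{equation}
Let $t\ge1$ and $\lambda_*:=\varepsilon_0/(g_{1/t}m_{1/t})\le1$. If $1/t\le\lambda\le\lambda_*$, then $\lambda g_\lambda m_\lambda\le\varepsilon_0$. Proposition \ref{prop:Key} and \eqref{eq:Trivial} with $s=t/4$ then give
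$$
\mathcal N(\lambda)\lesssim g_{1/t}^2\,e^{\lambda t/2}q(t/4).
$$
For $\lambda\ge\max(1/t,\lambda_*)$ we use $\mathcal N(\lambda)\lesssim\lambda g_{1/t}$. Substitution in \eqref{eq:Laplace} gives
$$
u(t)\lesssim g_{1/t}^2\,q(t/4)+\frac{g_{1/t}}{t}\,e^{-\lambda_*t/2}.
$$
By Lemmas \ref{lem:Local} and \ref{lem:Cap}, this is the upper bound in Theorem \ref{thm:Main}(i).

\section{The Reverse Inequality}\label{sec:Reverse}

We now show that $u(t)$ dominates each term of \eqref{eq:Theta}. Let $t\ge1$ and $\lambda=1/t$. By the spectral theorem,
\begin{equation}\label{eq:Start}
t^2u(t)\ge\ip{e^{-t\Delta}w_\lambda}{w_\lambda}.
\end{equation}
Use first $p\ge p_E\ge0$ and Lemma \ref{lem:Dom}, and then the inequality $(1+s)^{-2}\ge e^{-2s}$:
\begin{align*}
\ip{e^{-t\Delta}w_\lambda}{w_\lambda}&\gtrsim g_\lambda^2\ip{e^{-t\Delta_E}v_\lambda}{v_\lambda}\\
&=g_\lambda^2t^2\ip{e^{-t\Delta_E}(1+t\Delta_E)^{-2}\psi}{\psi}\ge g_\lambda^2t^2q(3t).
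\end{align*}
Hence
\begin{equation}\label{eq:Lower}
u(t)\gtrsim h(t)^2q(3t).
\end{equation}

For the second term put $Y:=tg_\lambda/\norm{w_\lambda}^2$. Since $\ip{\Delta w_\lambda}{w_\lambda}\le g_\lambda$, Jensen's inequality for the spectral measure of $w_\lambda$ and \eqref{eq:Start} give
$$
u(t)\ge t^{-2}\norm{w_\lambda}^2e^{-Y}=\frac{g_\lambda}{t}\,\frac{e^{-Y}}{Y}\ge\frac{g_\lambda}{t}\,e^{-2Y}.
$$
By \eqref{eq:Dom} and Lemma \ref{lem:Cap}, $Y\lesssim t/(h(t)m(t))$. This completes the proof of Theorem \ref{thm:Main}(i).

\section{Off-Diagonal Estimates}\label{sec:Off}

We now know that $u\asymp\Theta_b$ on $(0,\infty)$. Theorem \ref{thm:Main}(ii) is therefore contained in the following proposition, a convolution form of the gluing estimates of \cite[Section 3]{GS09}.

\begin{prop}\label{prop:Off}
For all $x,y$ outside a fixed compact set and all real $t$,
\begin{equation}\label{eq:Half}
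(\varphi_y*u)(t-\tfrac12)\lesssim p(t,o,y)\lesssim(\varphi_y*u)(t+\tfrac12),
\end{equation}
and
\begin{equation}\label{eq:Off}
(\varphi_x*u*\varphi_y)(t-1)\lesssim p(t,x,y)-p_E(t,x,y)\lesssim(\varphi_x*u*\varphi_y)(t+1).
\end{equation}
\end{prop}

\begin{proof}
Let $K'$ be a compact set with smooth boundary whose interior contains $K\cup\supp\psi$. Let $U\supset K'$ be a connected, relatively compact open set, and take $x,y\notin\overline U$. Let $X$ be the diffusion with transition density $p$, and let $\tau$ and $\tau'$ be its hitting times of $K$ and $K'$. Expectations are taken over the event that the hitting time is finite. Hunt's formula gives
\begin{equation}\label{eq:Hunt}
\begin{split}
p(t,x,y)-p_E(t,x,y)&=\mathbb E_x\,p(t-\tau,X_\tau,y)\\
&\le p(t,x,y)-p_{\M\setminus K'}(t,x,y)=\mathbb E_x\,p(t-\tau',X_{\tau'},y).
\end{split}
\end{equation}
If $y$ is replaced by $o$, both expectations equal $p(t,x,o)$.

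Put $\delta=1/6$. The function $e^{-r\Delta_E}\psi(z)$ is bounded below for $z\in\partial K'$ and $\delta\le r\le2\delta$. Likewise $\mathbb P_z(\tau\le\delta)$ is bounded below for $z\in\supp\psi$. The Markov property at the times $\tau'$ and $s$ thus gives
$$
\mathbb P_x(s-2\delta\le\tau'\le s-\delta)\lesssim\varphi_x(s)\lesssim\mathbb P_x(s<\tau\le s+\delta).
$$
By Tonelli's theorem, for every Borel function $a\ge0$ on $\R$ and every $T\in\R$,
\begin{equation}\label{eq:Hit}
\mathbb E_x\int_\delta^{2\delta}a(T-\tau'-r)\,dr\lesssim(\varphi_x*a)(T)\lesssim\mathbb E_x\int_0^\delta a(T-\tau+r)\,dr .
\end{equation}

Let $a(s):=p(s,o,y)$. The function $p(\cdot,\cdot,y)$, extended by zero to negative times, solves the heat equation on $\R\times U$. By \eqref{eq:Harnack},
\begin{equation}\label{eq:Sandwich}
a(s-r)\lesssim p(s,z,y)\lesssim a(s+r)
\end{equation}
for $s\in\R$, $z\in\partial K\cup\partial K'$ and $\delta\le r\le3\delta$. Insert this in \eqref{eq:Hunt}, and apply \eqref{eq:Hit} with $T=t\pm3\delta$. We obtain
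\begin{equation}\label{eq:OneStep}
(\varphi_x*a)(t-\tfrac12)\lesssim p(t,x,y)-p_E(t,x,y)\lesssim(\varphi_x*a)(t+\tfrac12).
\end{equation}

Estimate \eqref{eq:Sandwich} also holds with $y$ replaced by $o$ and $a$ by $u$. This follows from Lemma \ref{lem:Local} and the boundedness of $p(s,z,o)$ for $s\le1$ and $z\in\partial K\cup\partial K'$. Repeating the argument proves \eqref{eq:Half}. Substituting \eqref{eq:Half} in \eqref{eq:OneStep} proves \eqref{eq:Off}.
\end{proof}

\section{The Addition Law and Compact Surgery}

\subsection{Proof of Theorem \ref{thm:Add}}

Condition \eqref{eq:R} passes from the $h_i$ to their minimum $h$. We claim that it removes the exponential term from \eqref{eq:Theta}:
\begin{equation}\label{eq:Clean}
u(t)\asymp h(t)^2q(bt),\qquad t\ge1 .
\end{equation}
The lower bound is \eqref{eq:Lower}. For the upper bound we find $L\ge2$ such that
\begin{equation}\label{eq:AllLambda}
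\mathcal N(\lambda)\lesssim g_\lambda^2\,\mathcal N_E(L\lambda)\qquad(0<\lambda\le1/L).
\end{equation}
By Proposition \ref{prop:Key}, only the case $\lambda g_\lambda m_\lambda>\varepsilon_0$ needs attention. In that case \eqref{eq:Dom}, \eqref{eq:R} and Lemma \ref{lem:Cap} give
$$
m_{L\lambda}\lesssim\frac1{L\lambda\,g_{L\lambda}}\lesssim\frac{L^{\theta-1}}{\lambda g_\lambda}\lesssim L^{\theta-1}m_\lambda,
$$
with constants independent of $L$. Fix $L$ so large that $m_{L\lambda}\le m_\lambda/8$. Splitting the spectral integral for $m_\lambda$ at $L\lambda$ gives
$$
m_\lambda\le\lambda^{-2}\|\Pi^E_{L\lambda}\psi\|^2+4m_{L\lambda}.
$$
Hence $\lambda^2m_\lambda\lesssim\mathcal N_E(L\lambda)$, and by \eqref{eq:Trivial},
$$
\mathcal N(\lambda)\lesssim\lambda g_\lambda\le\varepsilon_0^{-1}g_\lambda^2\lambda^2m_\lambda\lesssim g_\lambda^2\,\mathcal N_E(L\lambda).
$$
This proves \eqref{eq:AllLambda}.

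In \eqref{eq:Laplace}, use \eqref{eq:AllLambda} and \eqref{eq:Trivial} for $\lambda\le1/L$, and $\mathcal N\le1$ for $\lambda>1/L$. The result is
$$
u(t)\lesssim h(t)^2q\big(t/(2L)\big)+e^{-t/L}.
$$
Jensen's inequality gives $q(s)\gtrsim e^{-Cs}$, so $e^{-t/L}\lesssim q(bt)$ for small $b$. This proves \eqref{eq:Clean}.

Now apply \eqref{eq:Clean} to $\M$ and to each $\M_i$. Since $q=\sum_iq_i$, the addition law follows for large $t$. For bounded $t$ it is trivial.

It remains to check \eqref{eq:R}. If $\M_i$ is non-parabolic, it holds with $\theta=0$. A non-compact Li--Yau manifold satisfies reverse doubling, $V_i(R)\gtrsim(R/r)^{\nu}V_i(r)$ for $R\ge r$, with some $0<\nu<2$. Hence
$$
h_i(T)-h_i(t)\lesssim\frac1{V_i(\sqrt t)}\int_t^T(t/s)^{\nu/2}ds\lesssim(T/t)^{1-\nu/2}\,h_i(t).
$$
For such ends, doubling makes the constant $b$ irrelevant and \eqref{eq:GIS} follows. \qed

\begin{rmk}
Suppose that all $\M_i$ are non-parabolic and that $W(t):=\sum_kp_k(1+t,o_k,o_k)$, $t>0$, satisfies $W(t)\lesssim W(2t)$. Then the Dirichlet kernels can be eliminated off the diagonal too. Write $P_x(t):=p_i(t,o_i,x)$ for $x\in E_i$. For $x,y$ in different ends and outside a compact set,
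$$
(P_x*W*P_y)(t-2)\lesssim p(t,x,y)\lesssim(P_x*W*P_y)(t+3).
$$
Indeed, $u\simeq W$ is integrable and doubling, and $u_i\lesssim u$. Thus
$$
u(t-1)\lesssim(u_i*u*u_j)(t)\lesssim u(t).
$$
Now combine \eqref{eq:Off} with \eqref{eq:Half} on $\M_i$ and $\M_j$. Time is not dilated in this estimate, so exact exponential rates are retained, for example on $\mathbb H^3\#\R^3$.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:Main}(iii)}

The functions $h,q,m$ are common to $\M$ and $\widetilde\M$. Let $H(t):=\int_0^t\tilde u$, so that $H\simeq h$, and let $Z(t):=t/(H(t)m(t))$. Part (i) gives constants $0<b_2\le b_1$ such that
$$
u(t)\lesssim H(t)^2q(b_2t)+\frac{H(t)}te^{-b_2Z(t)},\qquad\tilde u(t)\gtrsim\frac{H(t)}te^{-b_1Z(t)} .
$$
We may take $t$ large. By \eqref{eq:Lower} on $\widetilde\M$, the first term in the bound for $u(t)$ is $\lesssim\tilde u(b_2t/3)$. Call the second term $J$, and put $c:=b_2/(4b_1)$.

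If $H(t)>2H(ct)$, then $H(t)\le2t\,\tilde u(ct)$, so $J\le2\tilde u(ct)$. If $m(t)>2m(ct)$, then $m(t)\le t^2q(ct)$, so
$$
J\lesssim\frac{H(t)}{tZ(t)}=\frac{H(t)^2m(t)}{t^2}\le H(t)^2q(ct)\lesssim\tilde u(ct/3).
$$
In the remaining case $b_1Z(ct)\le b_2Z(t)$, so $J\lesssim\tilde u(ct)$. Thus $u(t)\lesssim\tilde u(bt)$ for some $b>0$. Interchanging the two manifolds and using Lemma \ref{lem:Local} finishes the proof. \qed

\section{Li--Yau Ends}

In this section we prove Theorem \ref{thm:LY}. Set $h_i(t)=D(x,t)=1$ for $0<t<1$. We need the exterior estimate of Grigor'yan and Saloff-Coste \cite[Theorems 3.1 and 4.9]{GS02}. If $\M_i$ is a Li--Yau manifold that is non-parabolic or satisfies (RCA), then for all $t>0$ and all $x,y\in E_i$ outside a sufficiently large compact subset of $\M_i$,
\begin{equation}\label{eq:Dir}
p_{E}(t,x,y)\asymp\frac{D(x,t)D(y,t)}{V_i(x,\sqrt t)}\,e^{-b\,d_i(x,y)^2/t}.
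\end{equation}
Here $d_i$ is the distance of $\M_i$. It differs from $d$ on $E_i\times E_i$ by a bounded amount, which is immaterial for $t\ge1$.

Choose $\psi$ supported where \eqref{eq:Dir} holds. For $x\in E_i$ outside a larger compact set, \eqref{eq:Dir} and symmetry give
\begin{equation}\label{eq:phi}
\varphi_x(s)\asymp\frac{D(x,s)}{h_i(s)V_i(\sqrt s)}\,e^{-b\abs x^2/s},\qquad s>0 .
\end{equation}
Recall that $h_i'(s)\simeq1/V_i(\sqrt s)$ for $s\ge1$. By doubling and \eqref{eq:GIS}, each of the functions $h_i(t)$, $V_i(\sqrt t)$, $u(t)$, $D(x,t)$ and $1-D(x,t)$ changes by a bounded factor when $t\ge1$ does.

\begin{lem}\label{lem:Phi}
For $x$ as above and $t\ge1$,
$$
\Phi_x(t):=\int_0^t\varphi_x(s)\,ds\asymp\big(1-D(x,t)\big)\,e^{-b\abs x^2/t}.
$$
\end{lem}

\begin{proof}
Let $a=\min(\abs x^2,t)$. For $s\le a$ we have $D(x,s)\simeq1$. The Gaussian factor in \eqref{eq:phi} absorbs any power of $a/s$, so
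$$
\int_0^a\varphi_x\asymp\frac{a\,e^{-b\abs x^2/a}}{h_i(a)V_i(\sqrt a)}\simeq\br{1-\frac{h_i(a)}{h_i(2a)}}e^{-b\abs x^2/a}.
$$
This proves the lemma if $t\le\abs x^2$. Otherwise $a=\abs x^2$, and $\varphi_x(s)\simeq h_i(a)h_i'(s)/h_i(s)^2$ for $s\ge a$. By doubling,
$$
\Phi_x(t)\simeq\br{\int_a^{2a}+\int_a^t}\frac{h_i(a)h_i'(s)}{h_i(s)^2}\,ds\simeq\int_a^{2t}\frac{h_i(a)h_i'(s)}{h_i(s)^2}\,ds=1-D(x,t).\qedhere
$$
\end{proof}

Let $x\in E_i$ and $y\in E_j$ lie outside a large compact set, let $t\ge4$, and let $T=t\pm1$. The convolution in \eqref{eq:Off} is an integral over the simplex $s_1+s_2+s_3=T$. For an upper bound, note that one of the three variables is at least $T/3$. For lower bounds, restrict any two of them to $[0,T/3]$. Up to the values of $b$ in the Gaussian factors, the convolution is therefore comparable to
$$
u(t)\Phi_x(t)\Phi_y(t)+h(t)\varphi_x(t)\Phi_y(t)+h(t)\Phi_x(t)\varphi_y(t).
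$$
Abbreviate $D_x=D(x,t)$, $h_k=h_k(t)$ and $V_k=V_k(\sqrt t)$. By \eqref{eq:GIS}, \eqref{eq:phi} and Lemma \ref{lem:Phi}, we obtain $e^{-b(\abs x^2+\abs y^2)/t}$ times
\begin{multline*}
(1-D_x)(1-D_y)\sum_k\frac{h^2}{h_k^2V_k}+\frac{hD_x(1-D_y)}{h_iV_i}+\frac{h(1-D_x)D_y}{h_jV_j}\\
=\sum_k\frac{\omega_k(x,t)\omega_k(y,t)}{V_k}-\delta_{ij}\frac{D_xD_y}{V_i}.
\end{multline*}
For large $b$, the subtracted term times $e^{-b(\abs x^2+\abs y^2)/t}$ is $\lesssim p_E(t,x,y)$. This follows from \eqref{eq:Dir}, since $d(x,y)\le\abs x+\abs y$ and $V_i(x,\sqrt t)\lesssim V_i(\sqrt t)e^{\abs x^2/t}$. Adding \eqref{eq:Dir} now gives \eqref{eq:Full}.

If $x$ or $y$ lies in the excluded compact set, use \eqref{eq:Harnack} to replace it by a fixed point further out in the same end. This alters the right side of \eqref{eq:Full} only through its constants. Finally, for bounded $t\ge1$, \eqref{eq:Full} is equivalent to \eqref{eq:LY}. That estimate holds for bounded times, because $\M$ satisfies doubling and the Poincar\'e inequality uniformly at bounded scales \cite[Chapter 5]{SC}. This proves Theorem \ref{thm:LY}. \qed

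\begin{rmk}\label{rmk:Grad}
Suppose in addition that, for some small $c>0$ and all $r\le c\abs x$, positive solutions of the heat equation on $(t-r^2,t]\times B(x,r)$ satisfy $\abs{\nabla v(t,x)}\lesssim r^{-1}\sup v$. This holds if $\mathrm{Ric}\ge-C\abs x^{-2}$ \cite{SZ}, and it is standard for the product ends of \cite{BS}. Take $r=c\min(\abs x,\sqrt t)$, and denote the right side of \eqref{eq:Full} by $\mathcal P_b(t,x,y)$. Theorem \ref{thm:LY} then gives, for some $b>0$,
$$
\abs{\nabla_xp(t,x,y)}\lesssim\br{\frac1{\abs x}+\frac1{\sqrt t}}\mathcal P_b(t,x,y),\qquad t\ge2 .
$$
No sharpness is claimed for this gradient bound.
\end{rmk}

\section{The Vertical Square Function}

In this section we prove Theorem \ref{thm:Square}. Let $\M_0$ be a complete connected manifold that contains an isometric copy of a neighbourhood of $K$ and agrees with $\R^N$ outside a compact set. It is a Li--Yau manifold.

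Cover $\M$ by balls $B=B(x_B,r_B)$, with $r_B=c\abs{x_B}$, such that the balls $4B$ have bounded overlap. For small $c$, each $4B$ can be regarded as a ball in one of $\M_0,\dots,\M_l$, which we call its model. Each region $2^k\le\abs x<2^{k+1}$ contains boundedly many of the points $x_B$, and $\mu(B)\simeq V_i(2^k)$ for those in $E_i$. Reverse doubling therefore gives
\begin{equation}\label{eq:Geom}
\sum_B\min\big(\mu(B),a^2/\mu(B)\big)\lesssim a\qquad(a>0).
\end{equation}

It suffices to consider $0\le f\in L^1\cap L^2$ with $\norm f_1=1$. Let $v=e^{-t\Delta}f$. Let $v_B$ be the heat extension of $f\one_{4B}$ in the model of $B$, and let $\mathcal G_B$ be the square function of that model.

\medskip\noindent\underline{\textit{Small Times.}}
The function $v-v_B$, extended by zero to $t\le0$, solves the heat equation on $\R\times4B$. Its norm in $L^1(4B)$ is at most $2$ at each time. The parabolic mean value inequality \cite[Section 5.2]{SC} gives $\abs{v-v_B}\lesssim1/\mu(B)$ on $\R\times2B$. By Caccioppoli's inequality,
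$$
\int_0^{r_B^2}\int_B\abs{\nabla(v-v_B)}^2d\mu\,dt\lesssim\frac1{\mu(B)} .
$$

\medskip\noindent\underline{\textit{Large Times.}}
Testing the heat equation on $\M$ with $\min(v,a)$, for $a>0$, gives
$$
\int_0^\infty\int_{\{v<a\}}\abs{\nabla v}^2d\mu\,dt\le\int_\M\int_0^{f}\min(s,a)\,ds\,d\mu\le a .
$$
By the mean value inequality again, $v<C/\mu(B)$ on $[r_B^2,\infty)\times B$. Taking $a=C/\mu(B)$ yields
$$
\int_{r_B^2}^\infty\int_B\abs{\nabla v}^2d\mu\,dt\lesssim\frac1{\mu(B)} .
$$

\medskip
It follows that $\mathcal Gf\le\mathcal G_B(f\one_{4B})+R_B$ on $B$, where $\int_BR_B^2\,d\mu\lesssim1/\mu(B)$. The operators $\mathcal G_B$ are of weak type $(1,1)$ by \cite{CDL}. Chebyshev's inequality, bounded overlap and \eqref{eq:Geom} now give, for every $\alpha>0$,
$$
\mu\{\mathcal Gf>2\alpha\}\lesssim\sum_B\frac{\norm{f\one_{4B}}_1}{\alpha}+\sum_B\min\br{\mu(B),\frac1{\alpha^2\mu(B)}}\lesssim\frac1\alpha .
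$$
This proves Theorem \ref{thm:Square}. \qed

\end{document}
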